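# Constant scalar curvature Kähler metrics after blowing up points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact Kähler manifold of dimension at least two admits a constant scalar curvature Kähler (cscK) metric after finitely many points are blown up. Any sufficiently dense finite set will do. This settles the point blow-up conjecture in all dimensions. More generally, on any Kähler manifold, compact or not, every smooth function strictly smaller than the scalar curvature is the scalar curvature of a Kähler metric on the blow-up at a discrete set. If the original metric is complete, the new one can be taken complete and arbitrarily Gromov–Hausdorff close to it.

## 1. Introduction

Hwang and Singer [HS] use the momentum construction to produce complete Kähler metrics of prescribed, usually constant, scalar curvature. Their existence theorems start from a family of cscK metrics on the base. The gluing theorems of Arezzo–Pacard [AP] and their successors (see [Sz1, DS]) likewise start from a canonical metric or a small deformation of one.

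A well-known conjecture asserts that no such hypothesis is needed if enough points may be blown up:

> Every compact Kähler manifold admits a cscK metric after blowing up sufficiently many points.

This is the Kähler analogue of Taubes' theorem on anti-self-dual metrics [Ta]. The weaker version for extremal metrics is commonly attributed to Donaldson. See [DS, Sz2] and the introduction of [SD] for the history.

**Previous results.**

- Kim, LeBrun and Pontecorvo [KLP] proved that rational and ruled surfaces have blow-ups carrying scalar-flat Kähler metrics.
- Arezzo and Pacard [AP] proved that a cscK manifold without holomorphic vector fields stays cscK after point blow-ups.
- The strongest result is due to Sjöström Dyrefelt [SD]. A smooth projective variety becomes cscK after blowing up the codimension-two base locus of a sufficiently positive Lefschetz pencil. This proves the conjecture for projective surfaces.
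- For an arbitrary compact Kähler manifold, Brown [Br] showed that points can be blown up with an arbitrarily small change of scalar curvature.

To my knowledge the conjecture was open in every dimension $n\ge3$.

### Results

All manifolds are connected and have complex dimension $n\ge2$. We normalize scalar curvature by $S(\omega)\,\omega^n=n\operatorname{Ric}(\omega)\wedge\omega^{n-1}$. The blow-up at a closed discrete set $P$ is $\pi:\operatorname{Bl}_PX\to X$, with exceptional divisors $E_p$. A set is *$\delta$-dense* if every point lies within distance $\delta$ of it.

**Theorem A.** *Let $(X,\omega)$ be a compact Kähler manifold. There is $\delta_0>0$ such that, for every finite $\delta_0$-dense set $P\subset X$, the manifold $\operatorname{Bl}_PX$ admits a cscK metric in a class*
$$\pi^*[\omega]-2\pi\sum_{p\in P}a_p[E_p],\qquad a_p>0.\tag{1}$$
*If $S(\omega)>0$, then $\delta_0$ can be chosen so that each such $\operatorname{Bl}_PX$ admits cscK metrics of positive, zero and negative scalar curvature.*

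In particular every Fano manifold, in any dimension, has a point blow-up with a scalar-flat Kähler metric.

**Theorem B.** *Let $(X,\omega)$ be any Kähler manifold, let $\sigma\in C^\infty(X)$ satisfy $\sigma<S(\omega)$, and let $\theta>0$. There are a closed discrete set $P\subset X$ and a Kähler metric $\tilde\omega$ on $\operatorname{Bl}_PX$ with*
$$S(\tilde\omega)=\sigma\circ\pi .$$
*If $\omega$ is complete, then $\tilde\omega$ can be chosen complete, with*
$$|d_{\tilde\omega}(x,y)-d_\omega(\pi x,\pi y)|\le\theta\quad\text{for all }x,y.$$

Thus every compact Kähler manifold, with any Kähler metric, is a Gromov–Hausdorff limit of cscK manifolds of the same dimension and with one fixed scalar curvature.

To describe the Kähler classes, put $\kappa=n(n-1)(2\pi)^n$. Let $f\ge0$ be smooth with compact support. Consider finite sets $P_k\subset\operatorname{supp}f$ with weights $a_p>0$, which depend on $k$. We say they are **distributed according to $f$** if there are $\delta_k\to0$ and $\Lambda$ such that
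$$d(p,p')\ge\delta_k\ \ (p\ne p'\in P_k),\qquad a_p^{n-1}\le\Lambda\delta_k^{2n},\tag{2}$$
$$\kappa\sum_{p\in P_k}a_p^{n-1}\phi(p)\longrightarrow\int_X\phi f\,\omega^n\qquad\text{for all }\phi\in C^0(X).\tag{3}$$

**Theorem C.** *Let $(X,\omega)$ be compact, let $c<\min S(\omega)$, and let $(P_k,a_p)$ be distributed according to $S(\omega)-c$. For large $k$, the class (1) on $\operatorname{Bl}_{P_k}X$ contains a cscK metric $\tilde\omega_k$. Moreover $S(\tilde\omega_k)\to c$, $\tilde\omega_k\ge C^{-1}\omega$, and $\tilde\omega_k\to\omega$ in the Gromov–Hausdorff sense and in $L^s(X)$ for all $1\le s<n$.*

Conversely, such convergence forces both $c\le S(\omega)$ and the law (3); see Proposition 8. Section 8 gives applications to equal weights and to Stein and quasi-projective manifolds. The proofs give no effective value of $\delta_0$.

### The idea

We insert a scalar-flat Burns–Simanca bubble at each point. A bubble of weight $a$ removes $\kappa a^{n-1}$ from the total scalar curvature. Under (2) and (3) the bubbles are much smaller than their spacing, yet together they lower the scalar curvature by $f$ on average.

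The gluing error is then of order one and does not tend to zero pointwise. It does tend to zero weakly. We show that this suffices, by inverting a limit equation in a negative Sobolev space and applying Schauder's fixed point theorem. No linear theory on the degenerating blow-ups is needed.

The analysis on a single bubble follows [AP, Sz1]. The critical scaling is analogous to the one producing the "strange term" of Cioranescu–Murat [CM]. For constant $\sigma$, the limit equation is the cscK equation twisted by a volume form. That equation appears in Berman–Berndtsson [BB], and Sha [Sh] studies it for $\sigma=0$.

## 2. Conventions and regularity

Write $\omega=i g_{j\bar k}dz^j\wedge d\bar z^k$, $\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$ and $\omega_v=\omega+i\partial\bar\partial v$. Functions are real, and pullbacks by $\pi$ are often suppressed. With $\mathcal Dv=\bar\partial\nabla^{1,0}v$, the linearization of $v\mapsto S(\omega_v)$ is [Sz1, Ch. 4]
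$$L_\omega v=-\Delta^2v-\langle\operatorname{Ric}\omega,i\partial\bar\partial v\rangle=-\operatorname{Re}\mathcal D^*\mathcal Dv+\tfrac12\langle\nabla S(\omega),\nabla v\rangle.\tag{4}$$

Fix $q=4n$ and $\alpha=\frac12$, so that $W^{3,q}\subset C^{2,\alpha}$. On a compact manifold, possibly with smooth boundary, $W^{1,q}$ is a Banach algebra and $W^{-1,q}$ is a module over it. Hence
$$S(\omega_v)=\operatorname{tr}_{\omega_v}\Big(\operatorname{Ric}\omega-i\partial\bar\partial\log\frac{\omega_v^n}{\omega^n}\Big)$$
defines a smooth map from a neighbourhood of $0$ in $W^{3,q}$ to $W^{-1,q}$.

Let $B_r\subset\mathbb C^n$ be the closed ball of radius $r$, and put $\Omega_b=i\partial\bar\partial(|z|^2+b)$.

**Lemma 1.** *There are $\varepsilon_1,C>0$ with the following property. If $b\in W^{3,q}(B_2)$ and*
$$\lambda:=\|b\|_{C^{2,\alpha}(B_2)}+\|S(\Omega_b)\|_{C^{0,\alpha}(B_2)}\le\varepsilon_1,$$
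*then $\|b\|_{C^{4,\alpha}(B_1)}\le C\lambda$.*

*Proof.* Let $g$ be the matrix of $\Omega_b$ and $F=\log\det g$, so $|F|\le C\lambda$. If a prime denotes a real first derivative, then
$$\partial_j(\det g\;g^{j\bar k}\partial_{\bar k}F)=-S(\Omega_b)\det g,\qquad g^{j\bar k}\partial_j\partial_{\bar k}b'=F'.$$
The first equation holds weakly and the second almost everywhere.

Apply interior Schauder theory [GT, Chs. 6, 8, 9] on shrinking balls. The first equation gives $F\in C^{1,\alpha}$, and then the second gives $b\in C^{3,\alpha}$. The coefficients are now $C^{1,\alpha}$, so the same equations give $F\in C^{2,\alpha}$ and $b\in C^{4,\alpha}$. At each step the norm is at most $C\lambda$. ∎

Rescaling and iterating shows that a Kähler metric with $W^{3,q}$ potentials and smooth scalar curvature is smooth. Its local $C^l$ bounds depend only on a $C^{2,\alpha}$ bound for the potential, a lower bound for the metric, and bounds for the scalar curvature and its derivatives.

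## 3. Inserting one bubble

### The model

Let $Y=\operatorname{Bl}_0\mathbb C^n$, with coordinate $w$ off the exceptional divisor $E$. For a metric $i\partial\bar\partial F(s)$ with $s=\log|w|^2$, put $\tau=F'$ and $\varphi(\tau)=F''$. The momentum construction gives
$$S=\frac{n(n-1)}{\tau}-\frac{(\tau^{n-1}\varphi)''}{\tau^{n-1}}.$$
The profile $\varphi=\tau-(n-1)\tau^{2-n}+(n-2)\tau^{1-n}$ on $[1,\infty)$ yields the scalar-flat Burns–Simanca metric on $Y$ (see [HS, AP, Sz1]):
$$\eta=i\partial\bar\partial(|w|^2+G).$$
Here $G-\log|w|^2$ is smooth on $Y$. If $n=2$, then $G=\log|w|^2$. If $n\ge3$, then $\nabla^jG=O(|w|^{4-2n-j})$ at infinity for all $j\ge0$. Also
$$C^{-1}\Omega_0\le\eta\le C(1+|w|^{-2})\Omega_0.\tag{5}$$

For a function or form $T$ on $Y$, define the norm of $C^{l,\alpha}_\gamma$ by
$$\|T\|_{l,\gamma}=\|T\|_{C^{l,\alpha}(\pi^{-1}B_2)}+\sup_{R\ge1}R^{-\gamma}\|T(R\,\cdot)\|_{C^{l,\alpha}(\{1\le|w|\le2\})}.$$
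The second term is applied to Euclidean components. Fix $\beta=\frac92-2n$.

The next lemma is standard [AP, Sz1]. We recall the argument.

**Lemma 2.** *The operator $L_\eta:C^{4,\alpha}_\beta\to C^{0,\alpha}_{\beta-4}$ is surjective, with finite-dimensional kernel.*

*Proof.* The operator $L_\eta=-\mathcal D^*\mathcal D$ is formally self-adjoint and asymptotic to the Euclidean $-\Delta^2$. Its indicial roots are integers, and none lies in $(4-2n,0)$. By weighted elliptic theory it is Fredholm, and its cokernel is its kernel at the dual weight $4-2n-\beta=-\frac12$.

An element $\psi$ of that kernel lies in $C^{4,\alpha}_\gamma$ with $\gamma=\min(\beta,-\frac12)$, since no indicial root is crossed. Integrating $\psi L_\eta\psi$ by parts over $\{|w|\le R\}$ produces boundary terms $O(R^{2\gamma+2n-4})$, which tend to zero. So $\nabla^{1,0}\psi$ is a holomorphic vector field that decays at infinity. By the theorems of Hartogs and Liouville it vanishes, and hence $\psi=0$. ∎

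Choose finitely many points of $Y$ such that evaluation at them is an isomorphism on the kernel of $L_\eta$. Let $\mathcal Z\subset C^{4,\alpha}_\beta$ consist of the functions vanishing at these points. Then $L_\eta:\mathcal Z\to C^{0,\alpha}_{\beta-4}$ is an isomorphism.

### The local surgery

Let $\eta_t$ denote $t^2\eta$ written in the coordinate $z=tw$. Let $\mathcal B$ be the set of $b\in C^{4,\alpha}(B_1)$ with vanishing 2-jet at $0$ and $\|b\|_{C^{4,\alpha}}\le\varepsilon_0$.

**Proposition 3.** *There are $\varepsilon_0,t_0,C>0$, depending only on $n$, with the following property. To each $b\in\mathcal B$ and $t\in(0,t_0]$ one can assign a Kähler metric $\tilde\Omega$ on $\operatorname{Bl}_0B_1$ such that:*

1. *Off $E$ we have $\tilde\Omega=\Omega_b+i\partial\bar\partial u$, where $u=0$ for $|z|\ge\frac12$ and $u-t^2\log|z|^2\in C^{4,\alpha}(\operatorname{Bl}_0B_1)$.*
2. *We have $\frac12\eta_t\le\tilde\Omega\le2\eta_t$, and $|\tilde\Omega-\Omega_b|\le C(t/|z|)^{2n-2}$ for $|z|\ge t$.*
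3. *The function $e(b,t)=S(\tilde\Omega)-S(\Omega_b)\circ\pi$ is supported in $\{\frac14\le|z|\le\frac12\}$, and $\|e\|_{C^{0,\alpha}}\le Ct^{2n-2}$.*
4. *We have $\big|\int e\,\Omega_b^n+\kappa t^{2n-2}\big|\le C(\|b\|_{C^{4,\alpha}}+t^2)\,t^{2n-2}$.*
5. *The map $(b,t)\mapsto e(b,t)\in C^0$ is continuous when $\mathcal B$ has the $C^4$ topology.*

*Proof.* Fix a smooth cutoff $\chi$ equal to $1$ for $|z|\le\frac14$ and to $0$ for $|z|\ge\frac12$. Put $\hat b(z)=\chi(z/2)b(z)$ and
$$h=i\partial\bar\partial\big(t^{-2}\hat b(tw)\big).$$
We regard $h$ as a form on $\mathbb C^n$ and, by pullback, on $Y$. Since $b=O(|z|^3)$ and $h$ is supported in $\{|w|\le1/t\}$, we have $\|h\|_{2,1}\le C\varepsilon_0t$. The support condition then gives
$$\|h\|_{2,1/2}\le C\varepsilon_0t^{1/2},\qquad\|h\|_{2,0}\le C\varepsilon_0.$$

*Step 1: an equation on $Y$.* We solve
$$S(\eta+h+i\partial\bar\partial\psi)=S(\Omega_0+h)\circ\pi,\qquad\psi\in\mathcal Z.\tag{6}$$
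On a fixed region, scalar curvature is a smooth map from $C^{2,\alpha}$ metrics to $C^{0,\alpha}$. Its derivatives are bounded on bounded sets of uniformly positive metrics. We use this on $\pi^{-1}B_2$ and on rescaled annuli.

Let $\mathcal E=S(\eta+h)-S(\Omega_0+h)\circ\pi$. Both $\eta$ and $\Omega_0$ are scalar-flat. So on $\pi^{-1}B_2$ the $C^{0,\alpha}$ norm of $\mathcal E$ is $O(\varepsilon_0t)$. On $\{|w|\ge1\}$, with $k_0=\eta-\Omega_0$,
$$\mathcal E=\int_0^1\!\!\int_0^1D^2S_{\Omega_0+sk_0+s'h}(k_0,h)\,ds\,ds'.$$
On $\{R\le|w|\le2R\}$ its scaled Hölder norm is therefore at most $CR^{-2}\cdot R^{2-2n}\cdot\varepsilon_0t^{1/2}R^{1/2}$. Thus
$$\|\mathcal E\|_{0,\beta-4}\le C\varepsilon_0t^{1/2}.$$

In the same way, for closed $(1,1)$-forms $k$ with $\|k\|_{2,0}$ small,
$$\|(L_{\eta+k}-L_\eta)\psi\|_{0,\beta-4}\le C\|k\|_{2,0}\|\psi\|_{4,\beta}.$$
Put $N(\psi)=S(\eta+h+i\partial\bar\partial\psi)-S(\eta+h)-L_\eta\psi$. Since $\beta\le2$, the map $N$ has Lipschitz constant at most $C(\varepsilon_0+r_0)$ on the ball of radius $r_0$ in $\mathcal Z$.

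Fix $r_0$ small, and then $\varepsilon_0$ small. The map $\psi\mapsto-L_\eta^{-1}(\mathcal E+N(\psi))$ is a contraction of this ball. Hence (6) has a unique solution there, and
$$\|\psi\|_{4,\beta}\le Ct^{1/2}.$$

*Step 2: cutting off.* Put $U(z)=t^2(G+\psi)(z/t)$, and add the constant $t^2\log t^2$ if $n=2$. Since $2+\frac12-\beta=2n-2$,
$$\|U\|_{C^{4,\alpha}(\{1/8\le|z|\le1\})}\le Ct^{2n-2},\qquad|\nabla^2U|\le C(t/|z|)^{2n-2}\quad(t\le|z|\le1).$$
Set $u=\chi U$. On $\{|z|\le\frac14\}$ we have $\tilde\Omega=t^2(\eta+h+i\partial\bar\partial\psi)$, so $e=0$ there by (6). For small $t_0$, statements 1–3 follow from these estimates.

*Step 3: the integral of $e$.* Put $A=\tilde\Omega-\pi^*\Omega_b$ and $A'=\operatorname{Ric}\tilde\Omega-\pi^*\operatorname{Ric}\Omega_b$. Apply the Poincaré–Lelong formula to the compactly supported functions $u$ and $\log(\tilde\Omega^n/\pi^*\Omega_b^n)$. For every closed $(n-1,n-1)$-form $\Theta$ it gives
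$$\int A\wedge\Theta=-2\pi t^2\int_E\Theta,\qquad\int A'\wedge\Theta=-2\pi(n-1)\int_E\Theta.$$
Now
$$\operatorname{Ric}\tilde\Omega\wedge\tilde\Omega^{n-1}-\operatorname{Ric}\Omega_b\wedge\Omega_b^{n-1}=A'\wedge\tilde\Omega^{n-1}+A\wedge\operatorname{Ric}\Omega_b\wedge\sum_{j=0}^{n-2}\tilde\Omega^j\wedge\Omega_b^{n-2-j}.$$
The form $\pi^*\operatorname{Ric}\Omega_b$ restricts to zero on $E$, and $\int_E\tilde\Omega^{n-1}=(2\pi t^2)^{n-1}$. Therefore
$$\int\big(S(\tilde\Omega)\tilde\Omega^n-S(\Omega_b)\Omega_b^n\big)=-\kappa t^{2n-2}.\tag{7}$$
This calculation holds for smooth potentials, and hence for $C^4$ potentials by approximation.

The left side of (7) equals
$$\int e\,\Omega_b^n+\int\big(e+S(\Omega_b)\big)(\tilde\Omega^n-\Omega_b^n).$$
By statement 2,
$$\int|\tilde\Omega^n-\Omega_b^n|\le Ct^{2n}+C\int_t^1(t/r)^{2n-2}r^{2n-1}dr\le Ct^{2n-2}.$$
Also $|e|+|S(\Omega_b)|\le C(t^2+\|b\|_{C^{4,\alpha}})$. This proves statement 4.

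*Step 4: continuity.* Suppose $b_j\to b$ in $C^4$ and $t_j\to t>0$. Every subsequence of the solutions $\psi_j$ has a further subsequence converging in $C^4_{\rm loc}$. The limit lies in the closed $r_0$-ball of $\mathcal Z$ and solves (6) for $(b,t)$. By uniqueness it is $\psi$. This proves statement 5. ∎

## 4. The limit equation

In Sections 4 and 5, $(X,\omega)$ is a Kähler manifold, $f\ge0$ is smooth with compact support, and $\sigma=S(\omega)-f$. We work in one of two cases:

- **(I)** $X$ is compact, $f>0$, and $D=X$.
- **(II)** $X$ is noncompact, and $D\Subset X$ is a smoothly bounded domain containing $\operatorname{supp}f$.

**Lemma 4.** *There are a finite-dimensional space $W\subset C^\infty(X)$, a number $\theta_0>0$, and a continuous map*
$$\Phi:\{R:\|R\|_{W^{-1,q}(D)}\le\theta_0\}\to W^{3,q}(D)\times W,\qquad\Phi(0)=0,$$
*such that $(v,\xi)=\Phi(R)$ satisfies*
$$S(\omega_v)=\sigma+(1+\xi)f\,\frac{\omega^n}{\omega_v^n}+R.\tag{8}$$
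*Moreover $\|v\|_{W^{3,q}}\le1$, $\frac12\omega\le\omega_v\le2\omega$ and $\|\xi\|_{C^1}\le\frac12$. In case (I) with $\sigma$ constant, $W$ consists of the constants.*

*Proof.* The map
$$\mathcal F(v,\xi)=S(\omega_v)-\sigma-(1+\xi)f\,\omega^n/\omega_v^n$$
is smooth into $W^{-1,q}(D)$ and vanishes at the origin. Its derivative there is $(v,\xi)\mapsto\mathcal Av-f\xi$, where $\mathcal A=L_\omega+f\Delta$. It suffices to find a bounded right inverse $\mathcal G$ of this derivative, since the inverse function theorem then applies to $\mathcal F\circ\mathcal G$.

*Case (I).* The elliptic operator $\mathcal A:W^{3,q}\to W^{-1,q}$ is Fredholm. Its range is the annihilator of $W:=\ker\mathcal A^*\subset C^\infty(X)$. The form $\int f\xi\xi'\omega^n$ is positive definite on $W$, so $fW$ is a complement to the range. This gives $\mathcal G$.

If $\sigma$ is constant, then $\nabla S(\omega)=\nabla f$, and (4) gives
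$$\mathcal Av=-\operatorname{Re}\mathcal D^*\mathcal Dv+\tfrac12\operatorname{div}(f\nabla v).$$
This operator is self-adjoint, and $-\int v\mathcal Av\,\omega^n=\int(|\mathcal Dv|^2+\frac12f|\nabla v|^2)\,\omega^n$. So $W=\mathbb R$.

*Case (II).* Take $W=0$. By doubling a larger domain, embed a neighbourhood of $\overline D$ isometrically as an open subset of a closed connected Riemannian manifold $Z$. Extend $\mathcal A$ to $Z$ as $-\Delta^2$ plus an operator of order two. Its adjoint has the same form.

Such operators have the unique continuation property from open sets. Indeed, the classical Carleman estimate for $\Delta$ [Hö, Ch. VIII] is
$$\sum_{j\le2}\lambda^{3/2-j}\|e^{\lambda\phi}\nabla^jw\|_{L^2}\le C\|e^{\lambda\phi}\Delta w\|_{L^2}.$$
Applied twice, it bounds $\sum_{j\le2}\lambda^{3-j}\|e^{\lambda\phi}\nabla^jw\|_{L^2}$ by $C\|e^{\lambda\phi}\Delta^2w\|_{L^2}$. Terms of order at most two are absorbed for large $\lambda$.

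Choose a nonzero smooth $\zeta\ge0$ supported in $Z\setminus\overline D$. By unique continuation, $\int\zeta ww'$ is positive definite on $\ker\mathcal A^*$. As in case (I), the map
$$W^{3,q}(Z)\times\ker\mathcal A^*\to W^{-1,q}(Z),\qquad(v,w)\mapsto\mathcal Av+\zeta w,$$
has a bounded right inverse. Compose it with a bounded extension operator $W^{-1,q}(D)\to W^{-1,q}(Z)$, and restrict $v$ to $D$. This gives $\mathcal G$. ∎

## 5. Inserting many bubbles

**Proposition 5.** *In case (I) or (II), let $(P_k,a_p)$ be distributed according to $f$, and let $\nu_k\to0$ be real numbers. For large $k$ there are $(v_k,\xi_k)\to0$ in $W^{3,q}(D)\times W$ and smooth Kähler metrics $\tilde\omega_k$ on $\operatorname{Bl}_{P_k}D$ such that:*

**(a)** *$S(\tilde\omega_k)=\sigma\circ\pi+\nu_k$.*

**(b)** *$\tilde\omega_k=\omega_{v_k}$ outside the balls $B(p,\delta_k/3)$. In case (I), the class of $\tilde\omega_k$ is (1) with the weights $(1+\xi_k(p))^{1/(n-1)}a_p$.*

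**(c)** *Let $\rho_k=\delta_k^{1+1/(2n)}$. Outside the balls $B(p,\rho_k)$, we have $|\tilde\omega_k-\omega|_\omega\to0$ uniformly. Each set $\pi^{-1}\overline B(p,\rho_k)$ has $\tilde\omega_k$-diameter at most $C\rho_k$. On $B(p,\rho_k)\setminus\{p\}$,*
$$C^{-1}\omega\le\tilde\omega_k\le C\big(1+a_p\,d(p,\cdot)^{-2}\big)\omega.$$

*Proof.* Write $\delta=\delta_k$ and $\|R\|_\delta=\sup|R|+\delta^\alpha[R]_{C^{0,\alpha}}$. For a constant $M$ to be chosen, set
$$\mathcal K_k=\{R\in C^0(\overline D):\ \|R\|_\delta\le M,\ \ \|R\|_{W^{-1,q}}\le\theta_0\}.$$
This is a nonempty compact convex subset of $C^0(\overline D)$. Below, constants $C$ are independent of $k$, $p$, $R$ and also of $M$. The threshold for "large $k$" may depend on $M$.

*Step 1: the surgery.* Let $R\in\mathcal K_k$ and $(v,\xi)=\Phi(R)$. Cover $\operatorname{supp}f$ by finitely many holomorphic charts in $D$ on which $\omega$ has a smooth potential. For each $p\in P_k$ choose one of them containing a ball of fixed size about $p$. Translate its coordinate $x$ so that $x(p)=0$. In this chart $\omega_v$ has a potential $\Psi$ with $\|\Psi\|_{C^{2,\alpha}}\le C$.

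Let $H_p$ be the positive Hermitian matrix such that the substitution $x=H_pz$ makes $\omega_v(p)$ standard. It depends continuously on $v$, and $H_p^{\pm1}$ are uniformly bounded. Put $r=c_0\delta$ and use the coordinate $z$ defined by $x=rH_pz$. Fix $c_0>0$ so small that $\{|z|\le2\}\subset B(p,\delta/3)$. By Taylor expansion,
$$r^{-2}\Psi(rH_pz)=|z|^2+\operatorname{Re}Q_p(z)+b_p(z).$$
Here $Q_p$ is a holomorphic polynomial of degree at most two, $b_p$ has vanishing 2-jet at $0$, and $\|b_p\|_{C^{2,\alpha}(B_2)}\le C\delta^\alpha$.

We have $\omega_v=r^2\Omega_{b_p}$. So (8) gives $\|S(\Omega_{b_p})\|_{C^{0,\alpha}(B_2)}\le C(1+M)\delta^2$. By Lemma 1, for large $k$,
$$\|b_p\|_{C^{4,\alpha}(B_1)}\le C\big(\delta^\alpha+(1+M)\delta^2\big)\longrightarrow0.\tag{9}$$
Define $t_p>0$ by
$$(rt_p)^{2n-2}=(1+\xi(p))\,a_p^{n-1}.$$
By (2),
$$t_p^{2n-2}\le C\delta^2.\tag{10}$$

So for large $k$, Proposition 3 applies to every $(b_p,t_p)$. On each ball $\{|z|\le1\}$, replace $r^2\Omega_{b_p}$ by $r^2\tilde\Omega$. This gives a Kähler metric $\tilde\omega(R)$ on $\operatorname{Bl}_{P_k}D$ with
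$$S(\tilde\omega(R))=S(\omega_v)+\sum_pe_p,\qquad e_p=r^{-2}e(b_p,t_p).$$
Put $J=\omega^n/\omega_v^n$ and define
$$T_k(R)=\nu_k-\sum_pe_p-(1+\xi)fJ.$$
Then (8) becomes
$$S(\tilde\omega(R))=\sigma+\nu_k+R-T_k(R).\tag{11}$$
We need a fixed point of $T_k$.

*Step 2: $T_k$ is bounded independently of $M$.* By Proposition 3(3) and (10),
$$\|e_p\|_\delta\le Cr^{-2}t_p^{2n-2}\le C.$$
The supports of the $e_p$ are at mutual distance at least $\delta/3$. Also $\|(1+\xi)fJ\|_{C^{0,\alpha}}\le C$ by Lemma 4. Hence $\|T_k(R)\|_\delta\le M_0$ for large $k$, where $M_0$ does not depend on $M$. Fix $M=M_0$.

*Step 3: $T_k$ is weakly small.* We claim that
$$\sup_{R\in\mathcal K_k}\|T_k(R)\|_{W^{-1,q}(D)}\longrightarrow0.\tag{12}$$
By Proposition 3(3)–(4), (9) and (10), uniformly in $p$ and $R$,
$$\int e_p\,\omega_v^n=-\kappa\big(1+\xi(p)+o(1)\big)a_p^{n-1},\qquad\int|e_p|\,\omega_v^n\le Ca_p^{n-1}.$$
By (3), the sum $\sum_pa_p^{n-1}$ is bounded.

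Fix $\phi\in C_c^\infty(D)$. The functions $\phi J$ are bounded in $C^{0,\alpha}$, so
$$\int\phi\sum_pe_p\,\omega^n=\sum_p\int\phi Je_p\,\omega_v^n=-\kappa\sum_pa_p^{n-1}\big(\phi J(1+\xi)\big)(p)+o(1).$$
The functions $\phi J(1+\xi)$ range over a fixed precompact subset of $C^0(\overline D)$, and the convergence in (3) is uniform on such a set. The right side is therefore
$$-\int\phi J(1+\xi)f\,\omega^n+o(1).$$
Hence $\int\phi\,T_k(R)\,\omega^n\to0$ uniformly in $R$.

Now take any sequence $R_k\in\mathcal K_k$. The functions $T_k(R_k)$ are bounded in $L^\infty$ and tend to zero as distributions. The embedding $L^\infty(D)\subset W^{-1,q}(D)$ is compact, so they tend to zero in $W^{-1,q}$. This proves (12).

*Step 4: the fixed point.* For large $k$, Steps 2 and 3 give $T_k(\mathcal K_k)\subset\mathcal K_k$.

Fix such a $k$, and suppose $R_j\to R$ uniformly in $\mathcal K_k$. The corresponding $v$ converge in $C^{2,\alpha}$, and the $\xi$, $H_p$ and $t_p$ converge. The $b_p$ converge uniformly, and hence in $C^4$ by (9). By Proposition 3(5), $T_k$ is continuous.

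Schauder's theorem now gives a fixed point $R_k$. Put $(v_k,\xi_k)=\Phi(R_k)$ and $\tilde\omega_k=\tilde\omega(R_k)$. By (12), $R_k\to0$ in $W^{-1,q}$, so $(v_k,\xi_k)\to0$. Equation (11) gives (a), and $\tilde\omega_k$ is smooth by Section 2. Proposition 3(1) gives (b).

Finally, $t_p\le C\delta^{1/(n-1)}$, while $|z|\ge C^{-1}\delta^{1/(2n)}$ outside $B(p,\rho_k)$. So $t_p/|z|\to0$ uniformly there. Statement (c) follows from Proposition 3(2), from (5), and from $v_k\to0$ in $C^2$. ∎

Two elementary lemmas will let us apply this proposition.

**Lemma 6.** *Let $Q_k\subset\operatorname{supp}f$ be $\delta_k$-dense in $\operatorname{supp}f$, with $\delta_k\to0$. Then there are finite subsets $P_k\subset Q_k$ and weights that are distributed according to $f$.*

*Proof.* Take a maximal $\delta_k$-separated subset of $Q_k$. It is finite and $2\delta_k$-dense in $\operatorname{supp}f$. Partition $\operatorname{supp}f$ into measurable sets $V_p\subset\overline B(p,2\delta_k)$. Set $\kappa a_p^{n-1}=\int_{V_p}f\omega^n$, and discard the points of weight zero. Then (2) is immediate, and (3) follows from uniform continuity. ∎

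**Lemma 7.** *Let $(X,\omega)$ be complete, and let $P_k$ be $\delta_k$-separated subsets of a compact set $K$, with $\delta_k\to0$. Let $\tilde\omega_k$ be metrics on $\operatorname{Bl}_{P_k}X$ that equal $\omega$ outside $K$ and satisfy Proposition 5(c). Then*
$$\sup_{x,y}|d_{\tilde\omega_k}(x,y)-d_\omega(\pi x,\pi y)|\to0.$$

*Proof.* Call the balls $\overline B(p,\rho_k)$, and their preimages, *holes*. Enlarge $K$ to contain them. Outside the holes, lengths in the two spaces agree up to a factor $1+o(1)$. In either space, travelling between distinct holes takes length at least $\delta_k/2$. So a path of length $\ell$ meets at most $1+2\ell/\delta_k$ holes.

Follow such a path. On reaching a hole, skip to the last time the path lies in that hole, and replace the skipped part by a path of length $O(\rho_k)$ in the other space. This produces a path in the other space, with corresponding endpoints, of length at most
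$$(1+o(1))\ell+C\rho_k(1+2\ell/\delta_k)=\ell+o(1)(1+\ell).$$
In particular $K$ has uniformly bounded diameter in both spaces. Now apply the estimate to the part of a minimizing geodesic between its first and last visits to $K$. ∎

## 6. Compact manifolds

**Proof of Theorem B for compact $X$.** Put $f=S(\omega)-\sigma>0$. Apply Lemma 6 with $Q_k=X$, then Proposition 5 with $\nu_k=0$, and then Lemma 7. ∎

**Proof of Theorem A.** We use the following result [AP, Theorem 1.1 and Corollary 1.1, numbered as in the arXiv version]. Let $(X',\omega')$ be a compact cscK manifold with no nonzero holomorphic vector fields. Then its blow-up at any finite set has cscK metrics in the classes $\pi^*[\omega']-\varepsilon^2\sum[E_p]$ for small $\varepsilon$. If $S(\omega')\ne0$, their scalar curvature has the same sign. If $S(\omega')=0$ and $c_1(X')\ne0$, the blow-up also has a scalar-flat Kähler metric.

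Fix $c<\min S(\omega)$, and let $Q_k$ be any sequence of finite $(1/k)$-dense sets. By Lemma 6 and Proposition 5, for large $k$ there is $P_k\subset Q_k$ such that $X_k'=\operatorname{Bl}_{P_k}X$ has a Kähler metric of scalar curvature $c$ in a class (1).

A holomorphic vector field on $X_k'$ descends to one on $X$ that vanishes on $P_k$. The holomorphic vector fields on $X$ form a finite-dimensional space, and $P_k$ becomes dense by (3). So $X_k'$ has no nonzero holomorphic vector fields for large $k$. Also $c_1(X_k')\neq0$, since it has degree $n-1$ on a line in an exceptional divisor.

The quoted result therefore applies to the remaining points $Q_k\setminus P_k$. Thus $\operatorname{Bl}_{Q_k}X$ has the required metric for all large $k$. Since the sequence $Q_k$ was arbitrary, a suitable $\delta_0$ exists. If $S(\omega)>0$, run the argument with a positive, a zero and a negative value of $c$. ∎

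**Proof of Theorem C.** Put $f=S(\omega)-c$. Consider the class (1) with all weights multiplied by $(1+\xi)^{1/(n-1)}$, where $\xi\in[-\frac12,\frac12]$. Its total scalar curvature and volume are
$$I_k(\xi)=\int S(\omega)\omega^n-(1+\xi)\kappa\sum a_p^{n-1},\qquad V_k(\xi)=\int\omega^n-(1+\xi)^{\frac n{n-1}}\sum(2\pi a_p)^n.$$
By (2) and (3), $\sum a_p^n\to0$ and $c_k:=I_k(0)/V_k(0)\to c$.

Apply Proposition 5 with $\sigma=c$ and $\nu_k=c_k-c$. By Lemma 4, $\xi_k$ is a constant. The function $I_k-c_kV_k$ vanishes at $0$ by definition, and at $\xi_k$ because $S(\tilde\omega_k)=c_k$. Its derivative tends uniformly to $-\int f\omega^n<0$. Hence $\xi_k=0$ for large $k$, and $\tilde\omega_k$ lies exactly in the class (1).

Lemma 7 gives Gromov–Hausdorff convergence, and Proposition 5(c) gives the lower bound. For $s<n$, since $a_p\le C\rho_k^2$,
$$\sum_p\int_{B(p,\rho_k)}\big(1+a_pd(p,\cdot)^{-2}\big)^s\omega^n\le C(\rho_k/\delta_k)^{2n}\to0.$$
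Together with Proposition 5(c), this gives convergence in $L^s$. ∎

The next result shows that the inequality on the scalar curvature and the distribution law are forced. It assumes no separation of the points.

**Proposition 8.** *Let $X$ be compact, let $\sigma$ be continuous, and let $\tilde\omega_k$ be Kähler metrics on $\operatorname{Bl}_{P_k}X$ in classes (1). Suppose that $S(\tilde\omega_k)-\sigma\circ\pi\to0$ uniformly, that $\tilde\omega_k\ge C^{-1}\omega$, and that $\tilde\omega_k\to\omega$ in $L^s(X)$ for some $s>n-1$. Then (3) holds with $f=S(\omega)-\sigma$. In particular $\sigma\le S(\omega)$.*

*Proof.* Put $F_k=\log(\tilde\omega_k^n/\omega^n)$. As currents on the blow-up,
$$i\partial\bar\partial F_k=\operatorname{Ric}\omega-\operatorname{Ric}\tilde\omega_k-2\pi(n-1)\sum[E_p].$$
Pairing with $n\phi\,\tilde\omega_k^{n-1}$, for $\phi\in C^\infty(X)$, gives
$$\kappa\sum a_p^{n-1}\phi(p)=n\int(\phi\operatorname{Ric}\omega-F_k\,i\partial\bar\partial\phi)\wedge\tilde\omega_k^{n-1}-\int\phi\,S(\tilde\omega_k)\tilde\omega_k^n.$$

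We have $\tilde\omega_k^{n-1}\to\omega^{n-1}$ in $L^{s/(n-1)}$. Since $|F_k|\le C\log(1+|\tilde\omega_k-\omega|)$, we have $F_k\to0$ in $L^r$ for every finite $r$. The nonnegative densities $\tilde\omega_k^n/\omega^n$ tend to $1$ in measure and have integral at most $\int\omega^n$, so they converge in $L^1$.

The right side therefore tends to $\int\phi\,(S(\omega)-\sigma)\,\omega^n$. Taking $\phi=1$ bounds the total weights, so the convergence extends to continuous $\phi$. ∎

## 7. Noncompact manifolds

**Proof of Theorem B for noncompact $X$.** Choose a smooth exhaustion function $\mu:X\to(0,\infty)$ with $\min\mu<1$. We construct finite sets $\emptyset=P^0\subset P^1\subset\cdots$ and Kähler metrics $\omega_j$ on $X_j=\operatorname{Bl}_{P^j}X$, starting from $\omega_0=\omega$. They will have the following properties.

1. The function $g_j=S(\omega_j)-\sigma$ vanishes on $\{\mu\le j\}$ and is positive on $\{\mu>j\}$.
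2. We have $P^{j+1}\setminus P^j\subset\{\mu\ge j\}$, and $\omega_{j+1}=\omega_j$ outside a compact set.
3. For each $i\le j$, the $C^j$ norm of $\omega_{j+1}-\omega_j$ on $\{\mu\le i-1\}$, measured by $\omega_i$, is at most $2^{-j-2}$.
4. If $\omega$ is complete, the map $X_{j+1}\to X_j$ changes distances by at most $2^{-j-1}\theta$.

*The inductive step.* Suppose $\omega_j$ is given. Choose a smooth function $0\le\chi\le1$ of $\mu$ that equals $1$ exactly on $\{\mu\le j+1\}$ and vanishes on $\{\mu\ge j+2\}$. Put $f=\chi g_j$, so that $\operatorname{supp}f\subset\{j\le\mu\le j+2\}$.

The set $\operatorname{supp}f$ is the closure of an open set, so its points off the existing exceptional divisors are dense in it. By Lemma 6, we can choose configurations among these points that are distributed according to $f$.

Apply Proposition 5, case (II), to $(X_j,\omega_j)$, with $D\supset\{\mu\le j+5\}$ and $\nu_k=0$. The resulting metrics $\tilde\omega_k$ have scalar curvature
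$$S(\omega_j)-f=\sigma+(1-\chi)g_j.$$
On any compact subset of $D\setminus\operatorname{supp}f$, for large $k$ they equal $\omega_j+i\partial\bar\partial v_k$ and have the fixed smooth scalar curvature $S(\omega_j)$. Since $v_k\to0$ in $C^{2,\alpha}$, Section 2 shows that $v_k\to0$ in $C^\infty_{\rm loc}(D\setminus\operatorname{supp}f)$.

Cut $v_k$ off across $\{j+3\le\mu\le j+4\}$ using a fixed cutoff, and extend the metric by $\omega_j$. On this compact region $g_j$ has a positive lower bound. So for large $k$ the new form is positive there and has scalar curvature greater than $\sigma$.

Take this metric as $\omega_{j+1}$. For large $k$, properties 1–3 hold by construction, and property 4 holds by Lemma 7.

*The limit.* By property 2, the set $P=\bigcup P^j$ is closed and discrete. By property 3, the $\omega_j$ converge smoothly on compact subsets of $\operatorname{Bl}_PX$ to a Kähler metric $\tilde\omega$. By property 1, $S(\tilde\omega)=\sigma\circ\pi$.

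Suppose $\omega$ is complete. The $\tilde\omega$-length of a path is the limit of its $\omega_j$-lengths. So property 4 gives
$$d_{\tilde\omega}(x,y)\ge d_\omega(\pi x,\pi y)-\theta.$$
Since $\pi$ is proper, closed $\tilde\omega$-bounded sets are compact. Hence $\tilde\omega$ is complete.

By property 4 again, a minimizing $\omega_j$-geodesic from $x$ to $y$ has length at most $d_\omega(\pi x,\pi y)+\theta$, and it projects into a compact set independent of $j$. Uniform convergence of the metrics over that set gives $d_{\tilde\omega}(x,y)\le d_\omega(\pi x,\pi y)+\theta$. ∎

## 8. Applications

**Corollary 9 (equal weights).** *Let $(X,\omega)$ be compact, and let $\varepsilon_N>0$ satisfy*
$$2\pi n(n-1)\,N\varepsilon_N^{n-1}\longrightarrow m,\qquad\int_X\big(S(\omega)-\min S(\omega)\big)\,\omega^n<m<\infty.$$
*For every large $N$, there are $N$ points of $X$ whose blow-up has a cscK metric in the class $\pi^*[\omega]-\varepsilon_N\sum[E_p]$.*

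*Proof.* Choose $c<\min S(\omega)$ such that $f=S(\omega)-c$ has $\int f\omega^n=m$. Triangulate $X$ so finely that each simplex lies in a real chart in which $f\omega^n$ is Lebesgue measure.

In each top-dimensional simplex, take the points of $h\mathbb Z^{2n}$ at distance at least $h$ from the boundary. In total there are $N(h)=(m+o(1))h^{-2n}$ such points. They are $C^{-1}h$-separated, and they equidistribute with respect to $f\omega^n$.

Given $N$, choose $h$ with $N\le N(h)=(1+o(1))N$ and discard the excess points. With $a_p=\varepsilon_N/2\pi$, conditions (2) and (3) hold, so Theorem C applies. ∎

These blow-ups have no nonzero holomorphic vector fields for large $N$. If $[\omega]=c_1(L)$ and $\varepsilon_N\in\mathbb Q$, they are therefore K-stable by Stoppa's theorem [St]. So every polarized manifold becomes K-stable after blowing up points with small equal weights.

**Corollary 10.** *Let $X$ be a Stein manifold, a smooth quasi-projective variety, or the total space of a holomorphic vector bundle over a compact Kähler manifold. Then the blow-up of $X$ at some closed discrete set admits a complete cscK metric.*

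*Proof.* By Theorem B it suffices to find a complete Kähler metric with bounded scalar curvature. In the last two cases, $X$ is the complement of a simple normal crossing divisor in a compact Kähler manifold. The standard Poincaré-type metrics on such a complement are complete and have bounded curvature.

If $X$ is Stein, let $u\ge0$ be a smooth strictly plurisubharmonic exhaustion. Let $y:[0,\infty)\to(0,1]$ be smooth and nonincreasing, with $|y'|,|y''|,|y'''|\le1$. Such a function can be made to decay as fast as we wish. Consider the closed form
$$\omega=y(u)^{-7}\omega',\qquad\omega'=i\partial\bar\partial u-7\,\frac{y'}{y}(u)\,i\partial u\wedge\bar\partial u\ \ge\ i\partial\bar\partial u.$$
In a fixed chart, $\omega'$ and its first two derivatives are $O(y^{-3})$. So the second derivatives of $\log\det\omega$ are $O(y^{-6})$, while the inverse of $\omega$ is $O(y^7)$. Hence $|S(\omega)|(x)\le C(x)\,y(u(x))$, where $C(x)$ is locally bounded and independent of $y$. If $y$ decays fast enough, then $\omega$ is complete and $S(\omega)$ is bounded. ∎

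Finally, we return to the setting of [HS], using its conventions. Let $(M^m,\omega_M)$ be compact with positive scalar curvature $\sigma_M$, not necessarily constant. Let $L\to M$ be a Hermitian holomorphic line bundle with curvature $-\omega_M$.

The momentum profile $\varphi=2\tau/(1+\tau)^m$ gives a complete metric on $L$. By the scalar curvature formula of [HS], it has scalar curvature $\sigma_M/(1+\tau)>0$. Theorem B then yields a complete scalar-flat Kähler metric on the blow-up of $L$ at a discrete set, without the $\sigma$-constancy hypothesis of [HS].
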